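\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{The genealogy of the entire population and the limit shape\\
of Brunet-Derrida particle systems with neutral mutation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider $N$ individuals whose fitness and neutral type perform Brownian
motions, and remove the least fit individual at each birth. The coalescent
predicted for samples of fixed size does not come down from infinity. The dual
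Fleming-Viot process therefore determines neither the fixation time of the
population nor the range of its types.

We find both to leading order. The most recent common ancestor of the whole
population lived $(\pi^{-2}+o(1))\log^3N\,\log\log N$ time units ago. The number
of ancestors at time $t\log^3N$ before the present is a power of $N$, with an
explicit exponent that differs from the Bolthausen-Sznitman value. The rescaled
cloud of individuals converges to a half-ellipsoid, with semi-axis $\log N$ in
fitness and $\pi^{-1}\log^2N$ in each neutral direction. This disproves the
conjecture of N.~Berestycki and Zhao that the neutral diameter has exponent $3/2$.
\end{abstract}

AMS subject classification. {\em Primary:} 60K35; 60J80; 92D10.
{\em Secondary:} 60G09; 92D15.

\section{Introduction and main results}

\subsection{Motivation}

Generalised Fleming-Viot processes describe populations in which single
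individuals occasionally found macroscopic families. Birkner, Blath, M\"ohle,
Steinr\"ucken and Tams \cite{BBMST} constructed them, for every
$\Xi$-coalescent and with neutral mutation, as limits of particle systems. They
showed that such processes arise from recurrent bottlenecks, and they related
fixation in finite time to the descent of the coalescent from infinity
\cite[Section~5.3]{BBMST}.

Natural selection is expected to produce large families without any being built
into the reproduction law. Brunet, Derrida, Mueller and Munier
\cite{BDMM06,BDMM07} studied populations in which only the $N$ fittest
individuals survive. They predicted that a sample of fixed size has the
Bolthausen-Sznitman coalescent as its genealogy, with pairs merging at rate
$\pi^2/\log^3N$. For branching Brownian motion with absorption, convergence to
this coalescent was proved in \cite{BBS13}.

The Bolthausen-Sznitman coalescent stays infinite \cite{S00}. In the dual
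Fleming-Viot process no type ever fixes, and under Brownian mutation the support
is not compact \cite{BB09}. A finite population does have a common ancestor and a
bounded range of types. These are governed by families whose frequencies vanish
as $N\to\infty$, so they cannot be read off from the limit. We determine them for
the standard model of selection, the $N$-particle branching Brownian motion.

\subsection{A population with selection and neutral mutation}

Fix $d\ge1$. Each of $N$ individuals has a {\em fitness} $x\in\R$ and a neutral
{\em type} $z\in\R^d$, and the pairs $(x,z)$ move as independent standard
Brownian motions. Each individual gives birth at rate $1/2$ to a copy of itself.
At every birth an individual of minimal fitness is removed.

The present is time $0$. The population is started from an {\em arbitrary}
configuration at a time not later than $-\log^4N$. This includes the population
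in equilibrium, seen from its least fit member (see \cite{BT24} for the
equilibrium of the fitnesses).

Sample $n=n_N\le N$ individuals at time $0$, uniformly and without replacement.
Let $D(s)$ be the number of their ancestors at time $-s$, and let
$H=\inf\{s:D(s)=1\}$. The choice $n=N$ gives the entire population.

\subsection{Results}

For $0\le y<1$ put
\begin{equation}\label{g}
 g(y):=\frac{\pi^2}{2}\Big(\frac1{(1-y)^2}-1\Big).
\end{equation}
For $\gamma\in(0,1]$ and $t>0$ define $y_\gamma(t)\in(0,\gamma)$ by
$\int_{y_\gamma(t)}^\gamma du/g(u)=t$. In particular, $y=y_1(t)$ solves
$\pi^2t=\log\frac{2-y}{y}-2(1-y)$.

\begin{theorem}\label{T1}
Suppose that $\log n/\log N\to\gamma\in(0,1]$. Then, for every $t>0$,
\[
 \frac{\log D(t\log^3N)}{\log N}\ \longrightarrow\ y_\gamma(t)
 \qquad\text{in probability.}
\]
\end{theorem}

\begin{theorem}\label{T2}
Under the same assumption,
\[
 \frac{H}{\log^3N\,\log\log N}\ \longrightarrow\ \frac1{\pi^2}
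 \qquad\text{in probability.}
\]
\end{theorem}

Let $\ell_0$ be the minimal fitness and $\bar z$ the mean type at time $0$. To
each living individual $u$ attach the point
\[
 P_u:=\Big(\frac{x_u-\ell_0}{\log N},\ \frac{\pi(z_u-\bar z)}{\log^2N}\Big),
\]
and let
$\mathbb H:=\{(\xi,\zeta)\in\R\times\R^d:\ \xi\ge0,\ \xi^2+|\zeta|^2\le1\}$.

\begin{theorem}\label{T3}
a) The set of the $N$ points $P_u$ converges to $\mathbb H$ in probability in the
Hausdorff metric. In particular, the diameter of the set of types is
$(2/\pi+o(1))\log^2N$.

b) Let $(\xi,\zeta)$ be an interior point of $\mathbb H$ and let $\eps>0$. For
every sufficiently small $r>0$, with probability tending to one,
\[
 \Big|\frac{\log\#\{u:|P_u-(\xi,\zeta)|<r\}}{\log N}
 -\big(\sqrt{1-|\zeta|^2}-\xi\big)\Big|\le\eps .
\]
\end{theorem}

\begin{remark}
1) The closest earlier work is that of N.~Berestycki and Zhao \cite{BZ18}, who
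introduced the model with neutral coordinates. Under a condition on the initial
state they proved a lower bound of order $\log^3N$ for the genealogical time, and
one of order $\log^{3/2}N$ for the neutral diameter. They conjectured that the
exponent $3/2$ is sharp, and they asked about the equilibrium shape of the cloud.
Theorem~\ref{T3} shows that the exponent of the diameter is $2$ and identifies
the shape.

2) The speed of the corresponding branching random walk was found in
\cite{BG10}. Maillard \cite{M16} obtained the fluctuations of the cloud on the
time scale $\log^3N$, for a special initial law. As he explains, the monotone
couplings in his proof do not preserve the genealogy. We use a monotone coupling
only to bound the total weight during an initial period.

3) Several tools are borrowed. The two barriers, the sine weight and the moment
estimates come from \cite{BBS13,M16}. Barriers that move with time go back to
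Kesten \cite{K78}; see also \cite{J12}. The random permutations in
Section~\ref{S5} are modelled on the exchangeability proofs in
\cite{DK99,BBMST}. Our population is not exchangeable, so we create local
exchangeability by Nummelin's splitting \cite{N78}. We then show that
{\em every} ancestral line benefits from it most of the time.

4) We neither use nor prove convergence of the genealogy of a sample of fixed
size. We also do not determine the fluctuations of $H$.
\end{remark}

The function $g$ has a simple meaning. The cloud has width about $\log N$. A
family that carries a fraction $N^{-y}$ of the reproductive value is confined to
the lower part of the cloud, of width $(1-y)\log N$. Comparing the principal
eigenvalues of the two strips gives $\dot y=g(y)$ on the time scale $\log^3N$. A
rescaled neutral velocity $v$ adds $|v|^2/2$ to this rate, and optimising over
$v$ gives the ellipsoid. This picture controls all but the last few ancestors,
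which need a separate argument.

The paper is organised as follows. Section~\ref{S2} collects moment estimates,
and Section~\ref{S3} locates the cloud. Sections~\ref{S4}, \ref{S5} and \ref{S6}
prove the three theorems. Section~\ref{S7} contains two examples.

\section{Branching Brownian motion in a strip}\label{S2}

\subsection{Notation and ingredients}

Throughout, $N$ is large and
\[
 a:=\log N,\qquad K:=(\log a)^2,\qquad \mu:=\sqrt{1-\pi^2/a^2},
\]
so that $N/2\le e^{\mu a}\le N$. Positive constants $c,C$ depend only on
parameters that are held fixed. We write {\em w.h.p.} for ``with probability
tending to one'' and {\em w.o.p.} for ``with probability at least
$1-Ce^{-cK}$''. An intersection of $a^{C}$ events that hold w.o.p.\ holds w.o.p.

We subtract $\mu t$ from the fitness at time $t$ and call the result the
{\em height} $x_u(t)$. The {\em weight} of a set of particles is
$\sum_ue^{\mu x_u}$. Let $M_t$ be the weight of the population, $\ell_t$ its
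minimal height, and $X(t)$ its ranked vector of heights. When individuals are
identified by their ranks, the heights and the genealogy after time $t$ depend on
the past only through $X(t)$.

The population is realised inside the {\em free} process, in which nobody is
removed. The filtration of the free process is $(\F_t)$. Removals occur at the
minimal height. Hence, while $\ell_t<b$, all free descendants of living
individuals whose paths stay above $b$ are alive.

For the free process started from one particle at height $x$, the many-to-one
formula and Girsanov's theorem give
\begin{equation}\label{mto}
 \E\sum_ue^{\mu x_u(t)}\Phi\big(x_u(s),s\le t\big)
 =e^{\mu x}e^{\pi^2t/2a^2}\,\E_x\Phi(B_s,s\le t),
\end{equation}
where $B$ is a standard Brownian motion. Given all heights and the genealogy, the
types are Brownian motions along the tree.

We also need a modulus of continuity. During a given period of length at most
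$a^4$, w.o.p.,
\begin{equation}\label{mod}
\begin{minipage}{0.85\textwidth}
no line of the population changes height by more than $1$ within time $a^{-2}$,
or changes position in $\R^{1+d}$ by more than $a^{2/3}$ within time $1$.
\end{minipage}
\end{equation}
This is a union bound over a grid of time intervals. Each interval starts with
$e^a$ individuals, and the Gaussian tails are $e^{-ca^2}$ and $e^{-ca^{4/3}}$.

\subsection{Moment estimates}

Let $J=(b,R)$ have length $L\in[1,2a]$. Put
\[
 h_J(x):=\sin\frac{\pi(x-b)}L\,\1_J(x),\qquad
 G:=\frac{\pi^2}2\big(L^{-2}-a^{-2}\big).
\]
If $L=a(1-y)$, then $G=g(y)/a^2$. Let $Y^J_t(f)$ be the sum of
$e^{\mu x_u(t)}f(x_u(t))$ over the free particles whose paths have stayed in $J$.
Let $Y^{J,v}_t(f)$ be the contribution of the initial particle $v$, and put
\[
 \Sigma_t(f):=\sum_v\E\,Y^{J,v}_t(f)^2 .
\]
By independence, $\Sigma_t(f)$ bounds the variance of $Y^J_t(f)$. For $f\ge0$ it
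still does so if each family counts only some of its particles. Finally, let
$Q_t$ be $e^{\pi^2t/2a^2}$ times the semigroup of Brownian motion killed outside
$J$.

\begin{lemma}\label{mom}
a) We have $\E Y^J_t(f)=Y^J_0(Q_tf)$, $Q_th_J=e^{-Gt}h_J$ and $Q_t1\le Ce^{-Gt}$.
Moreover,
\[
 Q_t(x,y)\le C\,(1\vee L^2/t)^{3/2}L^{-1}e^{-Gt}h_J(x)h_J(y),
\]
and for $t\ge L^2$ the reverse inequality holds with $c$ in place of $C$.

In b) and c) assume that $Gt\ge-20$.

b) A particle at height $x$ has a descendant that reaches $[R,\infty)$ by time
$t$, without touching $b$ before, with probability at most
$C(1+t/L^2)e^{\mu(x-R)}$.

c) If $0\le f\le1$, then $\Sigma_t(f)\le C(1+t)e^{\mu R}Y^J_0(1)$. If $L\ge a/2$
and
\[
 e^{\mu x}(Q_rf(x))^2\le\theta^2e^{\mu x}h_J(x)^2+\eps
 \qquad(x\in J,\ 0\le r\le t),
\]
then
$\Sigma_t(f)\le C\big(\theta^2e^{\mu R}a^{-2}(1+t/a^2)+\eps(1+t)\big)Y^J_0(1)$.
\end{lemma}

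\begin{proof}
Part a) follows from \eqref{mto}, the sine expansion of the killed heat kernel,
and the inequality $|\sin k\varphi|\le k|\sin\varphi|$.

Part b) is trivial for $x\ge R$. For $x\in J$, stop the particles at $R$. Their
expected number is $e^{\mu(x-R)}\E_x[e^{\pi^2\sigma/2a^2};B_\sigma=R,\sigma\le t]$,
where $\sigma$ is the exit time of $J$. Split $[0,t]$ into windows of length
$L^2$. The window starting at $r$ contributes at most $CQ_r1\le C$ to the last
expectation.

For c), the many-to-two formula gives
\[
 \Sigma_t(f)=Y^J_0\Big(Q_t(e^{\mu\cdot}f^2)
 +\int_0^tQ_r\big(e^{\mu\cdot}(Q_{t-r}f)^2\big)\,dr\Big).
\]
The first bound follows at once. For the second, note that
$e^{\mu y}h_J(y)^2\le Ce^{\mu R}a^{-2}\psi(y)$, where
$\psi(y)=(R-y)^2e^{-\mu(R-y)}$ is bounded. The Green function of Brownian motion
killed at $R$ is at most $2(R-y)$, so $\int_0^{a^2}Q_r\psi\,dr\le C$. Summing
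over windows of length $a^2$ gives $\int_0^tQ_r\psi\,dr\le C(1+t/a^2)$.
\end{proof}

\section{The position of the cloud}\label{S3}

A configuration is {\em normalised} if its weight is $1$. Every configuration has
exactly one normalised translate. Put $h:=h_{(-a,0)}$ and
$Z(A):=\sum_{u\in A}e^{\mu x_u}h(x_u)$, and let $Z_t$ be the value of $Z$ for the
whole population at time $t$. The {\em balance} of a configuration is the value
of $Z$ for its normalised translate. The configuration is {\em good} if its
balance is at least $a^{-1/10}$.

We use the strips $J^+:=(-a-K,K)$ and $J^-:=(-a+K,-K)$. If the endpoints of $J$
are within $r$ of $-a$ and $0$, then $|h_J-h|\le Cr/a$. In the lemmas of this
section, time is counted from the initial configuration.

\subsection{One block of time}

\begin{lemma}\label{block}
Start from a normalised configuration, and let $4a^2\le\tau\le a^3/K$.

a) W.o.p., $M_t<e^{K/2}$ and $\ell_t<-a+K$ for all $t\le\tau$. For each
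$t\le\tau$, w.o.p.\ the living individuals whose line has left $J^+$ have total
weight at most $e^{-K/4}$.

b) Let $A$ be a set of initial individuals. Let $I\subset J^-$ be an interval of
length at least $1/a$, at distance at least $1$ from the ends of $J^-$, and put
$\omega_I:=a^{-1}\int_Ih_{J^-}$. W.o.p.\ the living descendants of $A$ that lie
in $I$ at time $\tau$ have weight at least $c\,\omega_I(Z(A)-CK/a)$.

c) Suppose the initial configuration is good, and let $1\le\lambda\le a^{1/20}$.
With probability at least $1-C/\lambda$,
\[
 cZ_0\le Z_\tau\le M_\tau\le\lambda Z_0
\]
and the balance at time $\tau$ is at least $c/\lambda$. In particular, the
configuration at time $\tau$ is good with probability at least $1-Ca^{-1/20}$.

d) If the initial configuration is good, then w.o.p.\ $\ell_t>-a-K^2$ for all
$t\in[5a^2,\tau]$.
\end{lemma}

\begin{proof}
For $J^\pm$ we have $G\tau\ge-20$ and $|G\tau|\le C$.

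a) Call a living individual {\em stray} if its line has stayed below $K$ and has
visited $(-\infty,-a-K]$. Divide $[0,t]$ into at most $t+1$ intervals of length
at most $1$, and classify the strays by the last interval containing such a
visit. There are $N$ individuals at the start of that interval. By the strong
Markov property, their free descendants that make a visit have expected weight at
most $CNe^{-\mu(a+K)}$ at its end. Afterwards the line stays in $J^+$, which
multiplies the expected weight by at most $C$. So the strays have expected weight
at most $Ca^3e^{-\mu K}$.

Let $\sigma$ be the first time at which $M_t\ge e^{K/2}$. Before $\sigma$ no
individual reaches $K$. Therefore
\[
 \E[M_j;\sigma>j]\le\E Y^{J^+}_j(1)+Ca^3e^{-\mu K}\le C .
\]
The process $e^{-\pi^2t/2a^2}M_t$ is a nonnegative supermartingale, so
$\P(j<\sigma\le j+1)\le Ce^{-K/2}$. Summing over $j$ shows that $\sigma>\tau$
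w.o.p. The bound on $\ell_t$ follows from $Ne^{\mu\ell_t}\le M_t$, and the last
assertion follows from Markov's inequality.

b) By a), w.o.p.\ all free particles that stay in $J^-$ are alive. For the
descendants of $A$, the variable $Y^{J^-}_\tau(\1_I)$ has mean at least
$c\,\omega_I(Z(A)-CK/a)$ and variance at most $Ca^3e^{-\mu K}$. Since
$\omega_I\ge ca^{-3}$, Chebyshev's inequality gives the claim.

c) In the same way, w.o.p.\ $Z_\tau\ge Y^{J^-}_\tau(h_{J^-})\ge cZ_0$. For every
normalised initial configuration, good or not, a) and Lemma~\ref{mom}~a) provide
an event $E$ that holds w.o.p.\ and satisfies
\begin{equation}\label{decay}
 \E[M_\tau;E]\le CY_0^{J^+}(h_{J^+})+e^{-K/4}\le C(Z_0+K/a).
\end{equation}
Markov's inequality now gives the bound on $M_\tau$. On the resulting event, the
translation that normalises $X(\tau)$ has size at most $\log a$. The new balance
is thus at least $Z_\tau/M_\tau-Ca^{-1}\log a\ge c/\lambda$.

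d) Fix an integer $j\in[4a^2,\tau]$ and put $r=10K$. By b), applied to
$I=(-a+K+1,-a+K+2)$, w.o.p.\ at least $Ne^{-2K}$ individuals are above $-a$ at
time $j$. For each of them, count the free descendants at time $j+r$ whose paths
stay above $-a-20K$. This count has mean at least $e^{5K}/2$ and second moment at
most $2e^{10K}$. W.o.p.\ the total exceeds $N$, so one of these lines is removed.
Hence there is a stopping time $\sigma\in[j,j+r]$ with $\ell_\sigma\ge-a-20K$.

The process $V_t=\sum_ue^{-x_u(t)}$, summed over the living individuals, has
drift $(1+\mu)V_t-\frac N2e^{-\ell_t}$. Since $V$ is nonnegative, it follows that
\[
 \E\Big[\int_0^\infty e^{-2s}e^{-\ell_{\sigma+s}}\,ds\,\Big|\,\F_\sigma\Big]
 \le 2V_\sigma/N\le2e^{a+20K}.
\]
So w.o.p.\ the process $\ell$ spends less than $a^{-2}$ time units of
$[\sigma,\sigma+r+2]$ at or below $-a-K^2+1$. By \eqref{mod}, no individual can
then be at or below $-a-K^2$ during $[j+r+1,j+r+2]$. Take the intersection over
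$j$.
\end{proof}

\subsection{Arbitrary initial configurations}

\begin{lemma}\label{burn}
Fix $\eps>0$. The configuration at any time $t\ge\eps a^3$ is good w.h.p.,
uniformly in $t$ and in the initial configuration.
\end{lemma}

\begin{proof}
By the Markov property we may take $t=\eps a^3$, $\eps\le1$, and a normalised
initial configuration. Put $m=\lfloor a/\sqrt{\log a}\rfloor$ and
$t_1=4ma^2=o(a^3)$.

We first show that $M_{t_1}\ge e^{-21a}$ w.h.p. The highest initial individual is
above $-2a$. W.h.p.\ it has more than $N$ free descendants at time $3a$, and all
their paths stay above $-20a$. So there is a stopping time $\sigma\le3a$ with
$\ell_\sigma\ge-20a$.

Two populations whose ranked heights are ordered coordinatewise can be coupled
so that they remain ordered \cite[Section~2.1]{BZ18}. At time $\sigma$, compare
with the configuration that has $\lceil\sqrt N\rceil$ individuals at $-20a$ and
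the others at $-a^2$. This configuration is good. Apply Lemma~\ref{block}~c) to
it on at most $K+1$ successive blocks. Each block multiplies its weight by at
least $ca^{-1/10}$, which proves the lower bound on $M_{t_1}$.

If a configuration is not good, \eqref{decay} shows that the next $4a^2$ time
units multiply the weight by at most $Ca^{-1/10}$ in expectation, outside an
event of probability $Ce^{-cK}$. The probability that $M_{t_1}\ge e^{-21a}$ and
that none of the configurations $X(4ka^2)$, $k<m$, is good is therefore at most
\[
 e^{21a}(Ca^{-1/10})^m+Cme^{-cK}\to0 .
\]
From the first good configuration, reach time $\eps a^3$ in at most $K+1$ blocks
and apply Lemma~\ref{block}~c) to each.
\end{proof}

We return to the convention that the present is time $0$, and we put
\[
 \kappa:=K^3,\qquad I^*:=[-a+\kappa+1,\,-a+\kappa+2].
\]

\begin{proposition}\label{front}
Let $T\le Ka^3$, and suppose that the population starts before time
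$-T-\eps a^3$, for a fixed $\eps>0$. After an $\F_{-T}$-measurable translation of
all heights, the event
\[
 \Omega:=\big\{|\ell_t+a|<\kappa\text{ and }M_t\le e^{\kappa/2}
 \text{ for all }t\in[-T,0]\big\}
\]
holds w.h.p. For each $t\in[-T,0]$, w.h.p.\ the individuals in $I^*$ at time $t$
have weight at least $e^{-\kappa}$.
\end{proposition}

\begin{proof}
Take a grid of mesh $a^3/2K$ that starts one step before $-T$, and normalise the
configuration at its first point. By Lemmas~\ref{burn} and \ref{block}~c),
w.h.p.\ the configurations at all the $O(K^2)$ grid points are good, and their
normalising translations are $O(K^2\log a)=o(\kappa)$. Apply parts a), b) and d)
of Lemma~\ref{block} to the overlapping blocks of length $a^3/K$ that start at
the grid points.
\end{proof}

Unless stated otherwise, $T=Ka^3$ and heights are measured after this
translation. On $\Omega$, all living lines stay in $(-a-\kappa,\kappa)$, and no
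line is removed above $-a+\kappa$.

\section{Counting ancestors: Proof of Theorem~\ref{T1}}\label{S4}

\subsection{The upper bound}

\begin{lemma}\label{upper}
Let $y_0\ge(\log n+\kappa)/a$ and $y_1,\dots,y_k\in[2\kappa/a,1]$. Let
$\rho_1,\dots,\rho_k>0$ have sum $t\le K$, and suppose that
\begin{equation}\label{stepU}
 y_{i-1}-y_i\le\rho_i\,g(y_i-2\kappa/a)-K/a,\qquad 1\le i\le k .
\end{equation}
Then $\E[D(ta^3);\Omega]\le e^{\kappa+ay_k}$.
\end{lemma}

\begin{proof}
Let $W_s$ be the number of free descendants of one particle, after time $s$, whose
paths stay above $b=-a-\kappa$. Put $q_s(x)=\E_x\min(1,nW_s/N)$. Each living
individual is sampled with probability $n/N$. It therefore suffices to show that
$q_{s_i}(x)\le e^{\mu x+ay_i}$ for all $x$, where
$s_i=(\rho_1+\dots+\rho_i)a^3$. Summing over the population at time $-ta^3$ then
gives the claim.

For $i=0$ the bound holds because $q_0(x)=(n/N)\1_{\{x>b\}}$. For the induction
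step, use the strip $J=(b,-ay_i+K)$, whose length is at most
$a(1-y_i+2\kappa/a)$. During the first $\rho_ia^3$ time units, either some
descendant reaches the top of $J$, or all descendants that matter stay in $J$.
By Lemma~\ref{mom}~a), b) and the subadditivity of $\min(1,\cdot)$,
\[
 q_{s_i}(x)\le Ca^4e^{\mu x+ay_i-\mu K}
 +Ce^{-a\rho_ig(y_i-2\kappa/a)}e^{\mu x+ay_{i-1}} .
\]
By \eqref{stepU}, each of the two terms is at most $\frac12e^{\mu x+ay_i}$.
\end{proof}

Fix $y\in(y_\gamma(t),\gamma)$, so that $\int_y^\gamma du/g(u)<t$. Take
$y_0=(\log n+\kappa)/a$ and a fine fixed partition $\gamma>y_1>\dots>y_k=y$.
Choose $\rho_i$ slightly larger than the corresponding terms of the upper Riemann
sum, with $\sum\rho_i\le t$. Then \eqref{stepU} holds for large $N$. Since $D$ is
nonincreasing, w.h.p.\ $D(ta^3)\le N^{y+o(1)}$. This is the upper bound in
Theorem~\ref{T1}.

We also need a bound for longer times. Fix $\eps\in(0,1/6)$ and take
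\[
 y_i=(1+\eps)^{-i}(1+\kappa/a),\qquad \rho_i=\eps(1+\eps)/\pi^2 .
\]
Since $g(u)\ge\pi^2u$, condition \eqref{stepU} holds as long as
$ay_i\ge C_\eps\kappa$. Consequently, for $n=N$ and all $t\le K$,
\begin{equation}\label{long}
 \E[D(ta^3);\Omega]\le\exp\Big(C_\eps\big(ae^{-(1-2\eps)\pi^2t}+\kappa\big)\Big).
\end{equation}

\subsection{The lower bound}

The next lemma also controls the types, for use in Section~\ref{S6}.

\begin{lemma}\label{lower}
Fix $\rho>0$ and $\Delta\in\R^d$. Let $0<y<y'$, with $2y'-y$ bounded away from
$1$, and suppose that
\begin{equation}\label{stepL}
 y'-y\ge\rho\,g(2y'-y+2\kappa/a)+\frac{|\Delta|^2}{2\rho}+\frac{2K}a .
\end{equation}
Let $J=(-a+\kappa,\,-a(2y'-y)-\kappa)$, and let $I\subset J$ be a unit interval at
distance at least $1$ from the ends of $J$. Start from a set of particles in
$I^*$ with weight at least $e^{-ay}$. Consider their free descendants after time
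$\rho a^3$ that
\begin{itemize}
\item have stayed in $J$ and lie in $I$, and
\item have a type displacement within distance $1$ of $a^2\Delta$.
\end{itemize}
W.o.p.\ these descendants have weight at least $e^{-ay'}$.
\end{lemma}

\begin{proof}
Let $w\ge e^{-ay}$ be the initial weight. On $I$ and on $I^*$ we have
$h_J\ge c/a$. By Lemma~\ref{mom}~a) and the form of the Gaussian density, the
weight in question has mean at least
\[
 w\,a^{-C}\exp\Big(-a\rho\,g(2y'-y+2\kappa/a)-\frac{a|\Delta|^2}{2\rho}\Big)
 \ge2w\,e^{-a(y'-y)} .
\]
By Lemma~\ref{mom}~c), its variance is at most $Ca^3e^{-a(2y'-y)-\kappa}w$. The
ratio of the variance to the squared mean is at most $Ca^3e^{-\kappa}$.
\end{proof}

On $\Omega$, the descendants found in Lemma~\ref{lower} are alive if the initial
particles are. With $I=I^*$ the lemma can be iterated.

Fix $0<y<y_\gamma(t)$. Choose a fine partition $y=y_0<\dots<y_k<\gamma$ and
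numbers $\rho_i>0$ with sum $t$, such that
\[
 \rho_i\,g(2y_i-y_{i-1})<y_i-y_{i-1}.
\]
This is possible because $\int_y^\gamma du/g(u)>t$. By Proposition~\ref{front},
w.h.p.\ the individuals in $I^*$ at time $-ta^3$ contain $N^{y-o(1)}$ disjoint
groups, each of weight at least $e^{-ay}$. Apply Lemma~\ref{lower} $k$ times with
$\Delta=0$. Each given group has w.h.p.\ at least $N^{1-y_k-o(1)}$ living
descendants at time $0$, and then the sample w.h.p.\ contains one of them, since
$y_k<\gamma$. By Markov's inequality, w.h.p.\ at least half of the groups have a
sampled descendant. Thus $D(ta^3)\ge N^{y-o(1)}$, and Theorem~\ref{T1} is proved.
\hfill$\square$

\section{The last ancestors: Proof of Theorem~\ref{T2}}\label{S5}

Types play no role in this section.

\subsection{The lower bound, and a reduction}

Fix a small $\eps<\gamma/2$. Put $y_i=(1+\eps)^iK^4/a$, and let $k$ be the last
index with $y_k\le\eps$. Put $\rho=\eps(1-20\eps)/\pi^2$. For $u\le1/10$ we have
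$g(u)\le\pi^2u(1+4u)$. Hence \eqref{stepL} holds with $\Delta=0$ for each pair
$(y_{i-1},y_i)$, $i\le k$.

At time $-k\rho a^3$ choose two disjoint groups in $I^*$, each of weight at least
$e^{-K^4}$. By Lemma~\ref{lower}, w.h.p.\ both have at least $N^{1-\eps-o(1)}$
living descendants at time $0$, and both are represented in the sample. Therefore,
w.h.p.,
\[
 H\ge k\rho a^3\ge(1-20\eps-o(1))\,\pi^{-2}a^3\log a .
\]
This is the lower bound in Theorem~\ref{T2}.

For the upper bound we may take $n=N$. By \eqref{long}, w.h.p.
\begin{equation}\label{reduced}
 D\big((1+3\eps)\pi^{-2}a^3\log a\big)\le e^{K^4}.
\end{equation}
It remains to show that these ancestors merge within a further time
$o(a^3\log a)$. Here the error $\kappa$ in the position of the cloud is too large
for a comparison with fixed barriers.

For the rest of the section put
\[
 \delta:=K^{-10},\qquad\tau:=\lfloor\delta a^3\rfloor .
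\]
The {\em share} $p(A)$ of a set $A$ of individuals is $Z(A)$ divided by the
value of $Z$ for the whole population, both computed after normalising the
configuration. In the next two lemmas, time is counted from the initial
configuration.

\subsection{Local exchangeability}

\begin{lemma}\label{mix}
Start from a good configuration, and let $A$ be a set of initial individuals with
$p(A)\ge a^{-1/2}$. Let $u_1,u_2$ be individuals alive at time $\tau$, whose
ranks are chosen by any rule that depends only on $X(\tau)$ and on independent
randomness. Then
\[
 \P(u_1\text{ descends from }A)\ge c\,p(A),\qquad
 \P(u_1\text{ and }u_2\text{ descend from }A)\ge c\,p(A)^2 .
\]
The constant $c$ does not depend on the rule.
\end{lemma}

\begin{proof}
Normalise the initial configuration and fix a small $\eta\in(0,1)$. The
{\em cells} are the intervals $[k\eta,(k+1)\eta)$, $k\in\mathbb Z$, that are
contained in $[-a+a^{0.95},-a^{0.95}]$. Let $\mathcal J$ be the set of integers
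in $[\tau/2,\tau-1]$.

\smallskip
{\em Step 1: Regular particles.}
Let $q$ be the sub-probability density of the displacement of a free particle
over time $\eta$, on the event that it does not branch and stays within distance
$1$ of its starting height. For a cell $I$ put $q_I(y)=\inf_{x\in I}q(y-x)$. The
total mass of $q_I$ is $1-\eps_\eta$, where $\eps_\eta\to0$ as $\eta\to0$,
uniformly in $N$. This is because the cell length $\eta$ is small compared with
$\sqrt\eta$.

Consider a particle at height $x\in I$ at time $j\in\mathcal J$. If the event
above occurs during $[j,j+\eta]$ and the particle ends at $y$, declare it
{\em regular at $j$} with probability $q_I(y)/q(y-x)$. The independent coins used
for this are included in $\F_{j+\eta}$. Given $\F_j$, the particles in $I$ are
regular independently, each with probability $1-\eps_\eta$. The endpoints of the
regular ones are i.i.d., with density proportional to $q_I$.

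\smallskip
{\em Step 2: Every line is regular most of the time.}
By Lemma~\ref{block}~a) and d), w.o.p.\ all living lines stay in $(-a-K^2,K)$
during $[\tau/2,\tau]$. From any point of this interval outside the cells,
Brownian motion leaves the interval within time $a^{1.9}$ with probability at
least $c$. By the strong Markov property, the probability that it stays in the
interval and is outside the cells at $a^{2.95}$ or more times of $\mathcal J$ is
at most $\exp(-ca^{1.05})$. By \eqref{mto}, the expected number of free particles
at time $\tau$ with such a path is at most $e^{2a}\exp(-ca^{1.05})$.

Next, let $r(u)$ count the times $j\in\mathcal J$ at which the ancestor of $u$ is
in a cell but is not regular. The weight after unit time of the free descendants
of a particle at height $0$ has a bounded second moment. By the Cauchy-Schwarz
inequality, each unit of time multiplies $\E\sum_ue^{\mu x_u+r(u)}$ by at most
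\[
 e^{\pi^2/2a^2}+C\sqrt{\eps_\eta}\le e^{1/200},
\]
provided that $\eta$ is small. We fix such an $\eta$. The probability that some
particle above $-2a$ at time $\tau$ has $r(u)\ge\tau/100$ is then at most
$e^{2a-\tau/200}$.

Thus, w.o.p., the line of {\em every} individual alive at time $\tau$ is regular
at $97\%$ or more of the times in $\mathcal J$. It follows that there is a
deterministic $j\in\mathcal J$ such that, with probability at least $0.9$, the
ancestors of $u_1$ and $u_2$ are both regular at $j$. Fix this $j$.

\smallskip
{\em Step 3: The composition of the cells.}
We claim that, with probability at least $0.9$, the following holds in every cell
at time $j$: at least two regular living individuals descend from $A$, and they
form a fraction at least $c\,p(A)$ of the regular living individuals. Call this
event $E_j$.

We have $Z(A)\ge a^{-0.6}$. By Lemma~\ref{block}~b), w.o.p.\ the descendants of
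$A$ in each cell $I$ have weight at least $c\,\omega_IZ(A)$. Their number is then
at least $\exp(a^{0.9})$, and w.o.p.\ at least a third of them are regular.
Heights within a cell differ by less than $1$. So it suffices to show that, with
probability at least $0.95$, every cell $I$ has total weight at most
$C\omega_IZ_0$.

By Lemma~\ref{block}~c) there is a constant $\lambda$ such that
$M_{j-4a^2}\le\lambda Z_0$ with probability at least $0.99$. Restart the process
at time $j-4a^2$ on this event, and use the strip
\[
 J=(-a-K,R),\qquad e^{\mu R}=a^{1/5}\lambda Z_0 .
\]
By Lemma~\ref{mom}~b), the top of $J$ is reached with probability $O(a^{-1/5})$.
Otherwise, by Lemma~\ref{block}~a), w.o.p.\ the weight in $I$ is at most
$Y^J_{4a^2}(\1_I)+e^{-K/4}$. On the cells, $h_J$ and $h_{J^-}$ are comparable, so
$Y^J_{4a^2}(\1_I)$ has mean at most $C\omega_IZ_0$.

For its variance we use
\[
 e^{\mu x}(Q_r\1_I(x))^2\le Ca^{0.6}\omega_I^2\,e^{\mu x}h_J(x)^2+e^{-K^2},
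 \qquad x\in J,\ 0\le r\le4a^2 .
\]
For $r\ge a^{1.8}$ this follows from Lemma~\ref{mom}~a). For $r<a^{1.8}$, either
$x\le-a^{0.95}/2$ and the factor $e^{\mu x}$ is negligible, or $x$ is far from
$I$ and $Q_r\1_I(x)\le C\exp(-a^{0.1}/8)$. Lemma~\ref{mom}~c) now bounds the
variance by $Ca^{-1.2}\omega_I^2Z_0^2$. Chebyshev's inequality and a union bound
over the $O(a)$ cells prove the claim.

\smallskip
{\em Step 4: Random permutations.}
Let $\mathcal G$ be generated by
\begin{itemize}
\item $\F_j$ and the set of living individuals that are regular at $j$,
\item the free subtrees, over $[j,j+\eta]$, of the other living individuals, and
\item for each cell, the {\em unordered} set of endpoints of its regular living
individuals.
\end{itemize}
Given $\mathcal G$, the endpoints are assigned to the regular individuals by
uniform random bijections, independently for different cells.

Run the selection on $[j,j+\eta]$ among the non-regular individuals only, removing
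the lowest of them at each birth. Let $E'_j\in\mathcal G$ be the event that all
these removals occur below $-a+K$. Regular individuals do not branch and stay
above $-a+K$. So on $E_j'$ this run agrees with the true one, and $X(j+\eta)$ is
determined by $\mathcal G$. Conversely, $E'_j$ occurs whenever all true removals
are below $-a+K$, so it holds w.o.p.

The ranks at time $j+\eta$ of the ancestors of $u_1,u_2$ depend on $\F_{j+\eta}$
only through $X(j+\eta)$. On $E'_j$ they are therefore conditionally independent
of the bijections, given $\mathcal G$. Condition on $\mathcal G$ and on these
ranks. With probability at least $1/2$, the events $E_j$ and $E'_j$ occur and both
ranks belong to endpoints of regular individuals. In that case each of the two
ancestors at time $j$ is uniform among the regular individuals of its cell.
They are equal if the two ranks are equal, drawn without replacement if the ranks
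differ and the cell is the same, and independent otherwise. Both inequalities
now follow from the definition of $E_j$.
\end{proof}

\subsection{Large families}

By Lemma~\ref{block}~c) there is a constant $\beta_0>0$ with the following
property: starting from any good configuration, the balance at time $\tau$ is at
least $\beta_0$ with probability at least $1/2$.

\begin{lemma}\label{fam}
There is a constant $\lambda_0$ such that the following holds. Start from a
configuration with balance at least $\beta_0$, and let
$\lambda_0\le\lambda\le K^4$. Then there is an $\F_\tau$-measurable set $B$ of
initial individuals, with set $A$ of living descendants at time $\tau$, such that
\[
 \E|B|\le C\delta e^{\lambda},\qquad
 \E[\,p(A);X(\tau)\text{ is good}\,]\ge c\,\delta\lambda .
\]
Moreover, with probability at least $c\delta$, the configuration $X(\tau)$ is good
and the descendants of a single initial individual have share at least $c$.
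\end{lemma}

\begin{proof}
Normalise the initial configuration. Define $R_1$ by $e^{\mu R_1}=a$, and put
$R_0=R_1-\lambda$ and $J_i=(-a+K,R_i)$. Let $G_i$ be the value of $G$ for $J_i$.
Let $B$ consist of the initial individuals with a free descendant that reaches
$[R_0,\infty)$ by time $\tau$, before touching $-a+K$. Lemma~\ref{mom}~b) gives
the bound on $\E|B|$.

The variable
\[
 U:=Y^{J_1}_\tau(h_{J_1})-Y^{J_0}_\tau(h_{J_1})\ge0
\]
counts only descendants of $B$. The functions $h_{J_0}$, $h_{J_1}$ and $h$ differ
by $O(K^4/a)$, and $G_i\tau\to0$. Hence
\[
 \E U=Z_0\big(e^{-G_1\tau}-e^{-G_0\tau}\big)+O(K^4/a)
 =(\pi^2+o(1))\,Z_0\,\delta\lambda .
\]
Lemma~\ref{mom}~c) with $f=h_{J_1}$ bounds the variance of $U$ by $C\delta$.
Since $\delta\lambda^2\le1$, we obtain $\E U^2\le C\delta$.

Let $E$ be the event that the conclusions of Lemma~\ref{block}~a) hold, that
those of Lemma~\ref{block}~c) hold with parameter $a^{1/20}$, and that
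$Z_\tau\le2$. Then $\P(E^c)\le C\delta$. To check the last condition, use the
strip $J=(-a-K,R_1)$. Its top is reached with probability at most $C\delta$.
Otherwise, on the other events, $Z_\tau\le Y^J_\tau(h_J)+o(1)$. The variable
$Y^J_\tau(h_J)$ has mean at most $1+o(1)$ and variance at most $C\delta$.

By the Cauchy-Schwarz inequality, $\E[U;E^c]\le C\delta$. On $E$, the
configuration $X(\tau)$ is good, the particles counted by $U$ are alive, and
renormalising changes the function $h$ by $O(K/a)$. Thus $p(A)\ge U/3-a^{-1/2}$
on $E$. If $\lambda_0$ is large, this gives $\E[p(A);E]\ge c\,\delta\lambda$.

Finally take $\lambda=\lambda_0$. If the family of each member of $B$ has share
less than $\eps_0$, then $p(A)\le\eps_0|B|$. Hence
\[
 c\delta\le\E[p(A);E]\le C\eps_0\delta
 +\P(E,\text{ some family has share at least }\eps_0).
\]
Choosing $\eps_0$ small gives the last assertion.
\end{proof}

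\subsection{Completion of the proof}

Consider one {\em step} of length $3\tau$. For a set $S$ of ranks at its end, let
$S'$ be the set of ranks of their ancestors at its start. For an integer
$\nu\in[2,e^{K^4}]$ define
\[
 m_\nu:=\min_{\nu\le|S|\le\nu^2}
 \E\Big[1-\frac{|S'|}{|S|}\ \Big|\ X(0),X(3\tau)\Big]\in[0,1].
\]
We claim that, for every good $X(0)$,
\begin{equation}\label{rate}
 \E[m_\nu\mid X(0)]\ge c\,\delta\log\nu .
\end{equation}

For fixed $X(0)$, let $S$ be a minimising set. It is a function of $X(3\tau)$.
With probability at least $1/2$, the balance at time $\tau$ is at least
$\beta_0$. On this event apply Lemma~\ref{fam} on $[\tau,2\tau]$ and
Lemma~\ref{mix} on $[2\tau,3\tau]$.

Suppose first that $\nu$ exceeds a large constant $\nu_0$. Take
$\lambda=\frac12\log\nu$, and let $u_1$ be a uniform element of $S$. We have
\[
 |S'|\le|S|-\#\{u\in S:u\text{ descends from }B\}+|B| .
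\]
The left side of \eqref{rate} is therefore at least
\[
 \tfrac12\big(c\,\delta\log\nu-Ca^{-1/2}-C\delta\nu^{-1/2}\big),
\]
which proves the claim in this case.

If $\nu\le\nu_0$, let $u_1,u_2$ be two distinct elements of $S$. By the last
assertions of Lemmas~\ref{fam} and \ref{mix}, they have the same ancestor at time
$\tau$ with probability at least $c\delta$. In that case
$1-|S'|/|S|\ge\nu_0^{-2}$. This proves \eqref{rate}.

\smallskip
Now follow the ancestors in \eqref{reduced} further back, in steps of length
$3\tau$. We will use $O(\delta^{-1}\log a)$ steps at most. By Lemmas~\ref{burn}
and \ref{block}~c), the event $\Gamma$ that the configurations at all their
endpoints are good holds w.h.p.

Condition on these configurations. By the Markov property, the ancestral maps
between ranks in different steps are then independent, and each has a law that
depends only on the two adjacent configurations. They are also independent of
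the genealogy after the latest step.

Consider $k=\lceil\delta^{-1}\sqrt{\log a}\,\r⌉$ consecutive steps, and let
$m_\nu^{(1)},\dots,m_\nu^{(k)}$ be the corresponding variables. Let
$D_{\rm late}$ and $D_{\rm early}$ be the numbers of ancestors at the later and
the earlier end of this period. On the event
$\{D_{\rm late}\le\nu^2,\ D_{\rm early}\ge\nu\}$, the number of ancestors stays in
$[\nu,\nu^2]$ throughout. Conditioning step by step, backwards in time, bounds
the conditional expectation of $D_{\rm early}$ on this event by
$\nu^2\prod_i(1-m_\nu^{(i)})$. We then integrate over the configurations,
forwards in time, using \eqref{rate}. This gives
\[
 \P(\Gamma,\ D_{\rm late}\le\nu^2,\ D_{\rm early}\ge\nu)
 \le\nu\,(1-c\,\delta\log\nu)^k\le e^{-c\sqrt{\log a}} .
\]

Apply this bound successively with $\nu=2^{2^i}$, starting from the largest $i$
with $2^{2^i}\le e^{K^4}$ and ending with $i=0$. There are $O(\log\log a)$ such
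periods. W.h.p., a single ancestor remains after a total time
\[
 O\big(a^3\sqrt{\log a}\,\log\log a\big)=o(a^3\log a).
\]
Together with \eqref{reduced}, this proves Theorem~\ref{T2}.\hfill$\square$

\section{The limit shape: Proof of Theorem~\ref{T3}}\label{S6}

Take $n=N$, and for $0\le y\le1$ put
\[
 F(y):=\int_0^y\frac{du}{\sqrt{2g(u)}}=\frac1\pi\sqrt{1-(1-y)^2}.
\]

\subsection{The distant past}

Let $k_0=\lceil\log a\rceil$. By Theorem~\ref{T2}, w.h.p.\ the population has a
single ancestor at time $-k_0a^3$. Denote its type by $z^*$. By \eqref{long},
w.h.p.\ $\log D(ka^3)\le C(ae^{-k}+\kappa)$ for all integers $k\le k_0$.

Condition on the heights and the genealogy. By a Gaussian union bound, w.o.p.\
none of the $D(ka^3)$ ancestral lines changes type by more than
\[
 C\sqrt{a^3(\log D(ka^3)+K)}
\]
during $[-(k+1)a^3,-ka^3]$. Summing over $k$ shows that, for every fixed $t\ge1$,
w.h.p.
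\begin{equation}\label{centre}
 \text{all ancestors at time $-ta^3$ have types within $Ce^{-t/2}a^2$ of $z^*$},
\end{equation}
where $C$ does not depend on $t$.

\subsection{The outer bound}

\begin{lemma}\label{outer}
Fix a unit vector $e\in\R^d$, $y\in(0,1]$ and $\eps>0$. W.h.p., the individuals
alive at time $0$ with $\langle e,z_u-z^*\rangle\ge(F(y)+\eps)a^2$ have weight at
most $e^{-ay}$. If $y=1$, w.h.p.\ there are no such individuals.
\end{lemma}

\begin{proof}
Fix $t$ with $Ce^{-t/2}<\eps/2$ in \eqref{centre}, and round $ta^3$ to an
integer. For an individual at time $s\ge-ta^3$, let $v(s)$ be $a^{-2}$ times the
displacement of its line in direction $e$ since time $-ta^3$. Fix $\eps'>0$ and
an integer $m$, and define
\[
 y_k=\frac km,\qquad g_k=g\Big(y_k-\frac1{2m}\Big),\qquad
 v_1=2\sqrt{t/m},\qquad v_{k+1}=v_k+\frac{1+\eps'}{m\sqrt{2g_k}}\quad(k\le m).
\]
We prove the following by induction on $k\le m+1$:
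\begin{equation}\label{layer}
\begin{minipage}{0.85\textwidth}
w.h.p., at all integer times in $[-ta^3,0]$, the living individuals with
$v\ge v_k$ have weight at most $e^{-ay_k}$.
\end{minipage}
\end{equation}

On $\Omega$, all lines stay in $(-a-\kappa,\kappa)$. By Lemma~\ref{mom}~a), the
expected weight for $k=1$ is at most $e^{C\kappa}e^{-av_1^2/2t}=e^{C\kappa-2a/m}$.
Markov's inequality and a union bound over the times give the case $k=1$.

Suppose that $\Omega$, \eqref{mod} and the event in \eqref{layer} for $k$ all
occur. Consider an individual with $v(j)\ge v_{k+1}$ at an integer time $j$. Let
$i$ be the smallest integer such that $v\ge v_k$ along its line at all integer
times in $[i,j]$. By \eqref{mod}, $v(i)\le v_k+1/a$, and in particular $i<j$. At
the integer times in $[i,j]$ its height is at most $-ay_k$, by \eqref{layer}. So,
again by \eqref{mod}, its line stays in the strip $(-a-\kappa,-ay_k+a^{3/4})$
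throughout $[i,j]$. This strip has $G\ge g_k/a^2$.

Put $\Delta_k=v_{k+1}-v_k-1/a$. Condition on $\F_i$, on the event that the weight
bound in \eqref{layer} holds at time $i$. The free descendants with the behaviour
just described have expected weight at most
\[
 Ce^{-ay_k}\exp\Big(-\frac{g_k(j-i)}{a^2}-\frac{a^4\Delta_k^2}{2(j-i)}\Big)
 \le Ce^{-ay_k-a\sqrt{2g_k}\,\Delta_k}\le Ce^{-ay_{k+1}-\eps'a/m}.
\]
Summing over $i$ and $j$ and using Markov's inequality gives \eqref{layer} for
$k+1$.

The function $1/\sqrt{2g}$ is monotone and integrable. Hence
$v_k-(1+\eps')F(y_k\wedge1)\to0$ uniformly in $k$ as $m\to\infty$. Choose $\eps'$
small and $m$ large, and take the least $k$ with $y_k\ge y$. This proves the first
assertion. For $y=1$ take $k=m+1$, and note that on $\Omega$ every individual has
weight greater than $e^{-ay_{m+1}}$.
\end{proof}

On $\Omega$, an individual with $(x_u-\ell_0)/a\ge\xi$ has weight at least
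$N^{-(1-\xi)-o(1)}$. Also, $\pi F(y)=|\zeta|$ is equivalent to
$1-y=\sqrt{1-|\zeta|^2}$. For the moment, centre the points $P_u$ at $z^*$ instead
of $\bar z$.

Apply Lemma~\ref{outer} with $e=\zeta/|\zeta|$ if $\zeta\ne0$, and use
$M_0\le e^{\kappa/2}$ if $\zeta=0$. For $|\zeta|\le1$ and $\xi\ge0$, a
sufficiently small ball around $(\xi,\zeta)$ then contains w.h.p.\ at most
\[
 N^{\sqrt{1-|\zeta|^2}-\xi+\eps}
\]
points. For $|\zeta|>1$ it contains none. The case $y=1$, applied to the
coordinate directions, shows that the points lie in a fixed bounded set. By
compactness, w.h.p.\ they all lie in any given neighbourhood of $\mathbb H$.

The same lemma, applied to finitely many directions, shows that w.h.p.\ at most
$N^{1-c}$ individuals have $|z_u-z^*|>\eps a^2$. Hence $\bar z-z^*=o(a^2)$ in
probability, and the two centrings are equivalent.

\subsection{The inner bound}

Let $(\xi,\zeta)$ be an interior point of $\mathbb H$. By continuity we may assume
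that $\zeta\ne0$. Put $y^*=1-\sqrt{1-|\zeta|^2}$, so that $0<\xi<1-y^*$. Fix
$\eps>0$ and a large integer $m$. Let $y_k=ky^*/m$, and for $1\le k<m$ define
\[
 g_k=g(y_{k+3}),\qquad\rho_k=\frac{(1-\eps)y^*}{2mg_k},\qquad
 \Delta_k=\rho_k\sqrt{2g_k}\,\frac\zeta{|\zeta|}.
\]
Then
\[
 \rho_kg_k+\frac{|\Delta_k|^2}{2\rho_k}=(1-\eps)(y_{k+1}-y_k),
\]
so \eqref{stepL} holds for $(y_k,y_{k+1},\rho_k,\Delta_k)$ when $N$ is large. As
$m\to\infty$,
\[
 t_m:=\sum_k\rho_k\to\infty,\qquad
 \sum_k\Delta_k\to(1-\eps)F(y^*)\frac\zeta{|\zeta|}=(1-\eps)\frac\zeta\pi .
\]

Start from the individuals in $I^*$ at time $-t_ma^3$. W.h.p.\ their weight
exceeds $e^{-ay_1}$. Apply Lemma~\ref{lower} $m-1$ times. Take $I=I^*$ in all
steps but the last, and in the last step take the unit interval centred at
$-a(1-\xi)$. This is permitted for large $m$, because $\xi<1-y^*$.

W.h.p.\ we obtain at least $N^{1-y^*-\xi-o(1)}$ living individuals at time $0$ in
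that interval, each with type displacement $a^2\sum_k\Delta_k+O(m)$. By
\eqref{centre}, their ancestors at time $-t_ma^3$ have types within
$Ce^{-t_m/2}a^2$ of $z^*$. Given $r>0$, choose $\eps$ small and $m$ large. Then
all these individuals satisfy $|P_u-(\xi,\zeta)|<r$.

This proves the lower bound in part b). Applying it to a finite net of interior
points of $\mathbb H$ completes the proof of part a).\hfill$\square$

\section{Examples}\label{S7}

\subsection{The system of Berestycki and Zhao}

In \cite{BZ18} the birth rate is $1$. Passing to this rate divides time by $2$ and
space by $\sqrt2$. In equilibrium, the diameter in the direction of selection,
the diameter in any orthogonal direction, and the time to the most recent common
ancestor are therefore asymptotic to
\[
 \frac{\log N}{\sqrt2},\qquad\frac{\sqrt2}{\pi}\log^2N,\qquad
 \frac{\log^3N\,\log\log N}{2\pi^2},
\]
respectively.

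The lower bound in \cite{BZ18} concerns a population that has run only for a time
of order $\log^3N$. The exponent $3/2$ already fails there, for every initial
configuration. Indeed, start at time $-ta^3$, with $t>0$ fixed, and use
Proposition~\ref{front} with $T=ta^3/2$. Fix a small $\rho\le t/2$ and a unit
vector $e$. At time $-\rho a^3$, order the individuals in $I^*$ by
$\langle e,z\rangle$, and split them into an upper and a lower half. W.h.p.\ each
half has weight at least $e^{-a/10}$.

Apply Lemma~\ref{lower} with $y=1/10$ and $y'=1/5$, taking
$\Delta=\sqrt{\rho/10}\,e$ for the upper half and the opposite vector for the
lower half. W.h.p.\ the diameter in direction $e$ at time $0$ is at least
$2\sqrt{\rho/10}\,\log^2N-2$.

\subsection{Comparison with the Bolthausen-Sznitman coalescent}

Consider the Bolthausen-Sznitman coalescent in which pairs merge at rate $\pi^2$.
It is the genealogy of one of the neutral Moran models of \cite{BBMST}. Started
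from $n$ blocks, it has $n^{e^{-\pi^2t}+o(1)}$ blocks at time $t$ \cite{Mo15}, and
its height is asymptotic to $\pi^{-2}\log\log n$ \cite{GM05}.

Theorem~\ref{T2} agrees with this height to leading order. The number of
ancestors does not agree. Since $g(y)>\pi^2y$ for $y>0$,
\[
 y_\gamma(t)<\gamma e^{-\pi^2t}\qquad\text{for all }\gamma\in(0,1]\text{ and }t>0 .
\]
The ratio of the two sides tends to $1$ as $\gamma\to0$. For $\gamma=1$ it tends
to $2e^{-2}$ as $t\to\infty$. Thus, once the sample size is a positive power of
$N$, the number of ancestors in the selected population is smaller than in the
neutral model by a power of $N$.

\end{document}
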